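\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,fullpage}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}{Definition}
\newenvironment{proof}{{\bf Proof:}}{\hfill\rule{2mm}{2mm}}
\DeclareMathOperator\Ex{E}
\DeclareMathOperator\Var{Var}
\DeclareMathOperator\dist{dist}
\DeclareMathOperator\Err{Err}
\newcommand{\sat}{{\sc Sat}}
\newcommand{\ip}[1]{\langle #1\rangle}
\newcommand{\ZZ}{\mathcal Z}

\title{Cores and the number of clusters of solutions\\ of random 3-\sat\ formulas}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Survey Propagation rests on a conjectured picture of the solutions of a random $k$-\sat\ formula: they form exponentially many well separated clusters, each described by a non-trivial core. We prove this picture for every $k\ge3$ at densities just below the satisfiability threshold. As the density approaches the threshold, every core has asymptotically the predicted size, and the exponential growth rate of the number of clusters is asymptotic to the Survey Propagation complexity. In particular, random 3-\sat\ has non-trivial cores. The proof deduces the geometry of all solutions from the recently established value of the threshold.
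\end{abstract}

\section{Introduction}

A random $k$-\sat\ formula of density $\alpha$ consists of $\lfloor\alpha n\rfloor$ independent uniform clauses, each on $k$ distinct variables out of $n$. The density $\alpha_s=\alpha_s(k)$ at which such formulas stop being satisfiable is now known. M\'ezard, Parisi and Zecchina predicted it \cite{MPZ}, Ding, Sly and Sun confirmed the prediction for large $k$ \cite{DSS}, and Carenini proved that a threshold exists for all $k$ \cite{Car}. Very recently Achlioptas and Vorobyev confirmed the prediction for all $k\ge3$ \cite{AV1,AV2}. For example, $\alpha_s(3)=4.26678\ldots$

The prediction, like the Survey Propagation algorithm, comes from a description of the solution space. Near the threshold the solutions should split into $e^{n\Sigma}$ distant clusters, where $\Sigma$ is an explicit function of $\alpha$ called the \emph{complexity}. Each cluster should be described by its \emph{core}, the partial assignment that remains of a solution when unconstrained variables are repeatedly erased.

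Rigorous support for this description has come mainly from larger $k$. Clustering is known for $k\ge8$ \cite{MMZ05,AR}. Achlioptas and Ricci-Tersenghi found non-trivial cores for $k\ge9$ and left the smaller values open \cite{AR}. Finer results hold for large $k$ \cite{DSS,CC}. For $k=3$ even the evidence has been mixed. Solutions found by algorithms have trivial cores \cite{MMW}, while enumeration of small instances points to a narrow frozen phase \cite{AZ}. Maneva and Sinclair \cite{MS} showed, subject to a numerical claim, that there are no non-trivial cores above density $4.453$. They raised the possibility that there are none just below the threshold either. The proof in \cite{AV2} avoids any correspondence between clusters and the objects it counts.

We prove the description near the threshold for all $k\ge3$. For $\delta>0$, a \emph{$\delta$-cluster} is a connected component of the graph that joins two solutions when their Hamming distance is at most $\delta n$. A variable is \emph{frozen} in a set of solutions if it is constant on the set. Let $q_1,\dots,q_k$ be independent samples from the Survey Propagation fixed point at $\alpha_s$ (see Section~2), and put
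\[
m=\Ex q_1,\qquad S=-\Ex\log(1-q_1\cdots q_k).
\]
The predicted fraction of frozen variables is $2m$, and the predicted complexity is asymptotic to $S(\alpha_s-\alpha)$ as $\alpha\uparrow\alpha_s$. We will see that $2m>0.8$.

\begin{theorem}\label{thm:main}
For every $k\ge3$ there is $\kappa>0$ with the following property. For every $\delta\in(0,\kappa)$ there is $\varepsilon>0$ such that, at each density $\alpha\in(\alpha_s-\varepsilon,\alpha_s)$, with high probability:
\begin{itemize}
\item[(a)] The core of every solution assigns between $(2m-\delta)n$ and $(2m+\delta)n$ variables.
\item[(b)] The $\delta$-clusters and the $\kappa$-clusters coincide. The cores of two solutions differ in at most $\delta n$ places if they lie in the same cluster, and in more than $\kappa n$ places otherwise. Every cluster has between $(2m-\delta)n$ and $(2m+\delta)n$ frozen variables.
\item[(c)] The number $N$ of clusters satisfies
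\[
(1-\delta)\,S(\alpha_s-\alpha)\le\frac1n\log N\le(1+\delta)\,S(\alpha_s-\alpha).
\]
\end{itemize}
\end{theorem}

\begin{corollary}
In an interval of densities immediately below the threshold, with high probability every solution of a random 3-\sat\ formula has a core with more than $0.8n$ assigned variables, and there are exponentially many distinct cores.
\end{corollary}

Thus the second alternative in the dichotomy of \cite{MS} is false, and the exact value that replaces their $4.453$ is $\alpha_s(3)$. The theorem has two limitations. We do not compute $\varepsilon$, and (c) gives the growth rate only to first order in $\alpha_s-\alpha$.

The proof starts from the interpolation bound of Franz and Leone \cite{FL} and Panchenko and Talagrand \cite{PT}. By \cite{AV2} this bound is tight at $\alpha_s$, so its error term vanishes. We perturb the interpolation to favor atypical solutions, and conclude that \emph{every} solution extends a partial assignment with the predicted local statistics. To turn that assignment into a core we need erasures to spread subcritically. This is the ``bug proliferation'' condition tested numerically in \cite{MPR,MMZ06}. We obtain it, too, from tightness. If erasures were supercritical, a second order perturbation would improve the bound. If they were exactly critical for $k=3$, a third order perturbation would. Finally, we count clusters by running the interpolation on a random subset of them.

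Some of our statements about the limiting tree have close relatives in \cite{AV2}. That paper verifies a stability hypothesis and an information inequality of the kind in \eqref{eq:info} below, and uses pure literals to complete a planted partial assignment. We prove the versions we need. Our only input from \cite{AV1,AV2} is Theorem~\ref{thm:AV}, whose proof is computer assisted. The few numerical inequalities added here can be checked on a calculator.

Section~2 contains the definitions, Section~3 the proof, and Section~4 some open questions.

\section{Technical definitions}

A \emph{partial assignment} is an element of $\{0,1,\ast\}^n$. We write $\tau\le\sigma$ if $\tau$ is obtained from $\sigma$ by replacing some values by $\ast$.

\begin{definition}{\rm
A clause \emph{supports} a variable $v$ under $\tau$ if the literal of $v$ is true and all its other literals are false. \emph{Whitening} repeatedly stars an assigned variable that has no supporting clause. The \emph{core} of a solution is the result of whitening it.}
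\end{definition}

We use three elementary facts (see \cite{MMW}). If $\tau\le\sigma$ and every assigned variable of $\tau$ is supported, then $\tau$ lies below the core of $\sigma$. If all but one of the literals of a clause are false in a core, the last one is true. Solutions at Hamming distance one have the same core.

Let $\mu$ be a law on $[0,1)$, whose samples we call \emph{surveys}. Form two independent lists, each of Poisson length with mean $k\alpha/2$. Each entry $\eta$ is a product of $k-1$ independent surveys. Let $\pi,\pi'$ be the products of $1-\eta$ over the two lists, and put
\begin{equation}\label{eq:sp}
Z=1-(1-\pi)(1-\pi'),\qquad q=\frac{(1-\pi)\pi'}{Z}.
\end{equation}
With $Z_{\rm cl}=1-q_1\cdots q_k$ for independent surveys $q_i$, let
\[
\Sigma(\alpha)=\Ex\log Z-(k-1)\alpha\Ex\log Z_{\rm cl}.
\]

\begin{theorem}\label{thm:AV}
{\rm(\cite[Theorem 2 and Table 1]{AV1}, \cite[Theorem 1.1 and Section 1.4]{AV2})}
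For $k\ge3$, random formulas are satisfiable with high probability below a density $\alpha_s$ and unsatisfiable above it. There is a law $\mu\ne\delta_0$ with $\Ex|\log(1-q_1)|<\infty$ such that, at $\alpha=\alpha_s$, the output $q$ of \eqref{eq:sp} has law $\mu$ and $\Sigma(\alpha_s)=0$. Moreover $4.2667<\alpha_s(3)<4.2668$, $\alpha_s(4)>9.93$, and $\alpha_s(k)\ge2^k\log2-2$ for $k\ge4$.
\end{theorem}

We fix this $\mu$, and take $\alpha=\alpha_s$ in \eqref{eq:sp} unless stated otherwise. Write
\[
d=k\alpha_s/2,\qquad m_j=\Ex q^j,\qquad c_j=d\,m_j^{k-1},\qquad m=m_1,\qquad c=c_1 .
\]
Then $\Ex\pi=e^{-c}$, and by symmetry $\Ex[\pi\pi'/Z]=1-2m$. Appending $\eta$ to the second list multiplies $Z$ by $1-\eta q$. Differentiating the Poisson means therefore gives $\Sigma'(\alpha_s)=-kS+(k-1)S=-S$. We use the Mecke formula and the Poincar\'e and Harris inequalities for Poisson processes \cite{LP}.

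\begin{lemma}\label{lem:mom}
All moments of $1/\pi$ and $1/(1-q)$ are finite. In particular $\sum_j m_j<\infty$.
\end{lemma}
\begin{proof}
Let $U=-\log\pi$. Since $1-q\ge\pi$ and $k\ge3$, we have $\Pr[-\log(1-\eta)>u]\le\Pr[U>u]^2$. Hence
\[
h(B):=\Ex e^{\theta\min(U,B)}\le\exp\Big(d\int_0^B\theta e^{\theta u}\Pr[U>u]^2\,du\Big).
\]
Choose $u_0$ with $d\Pr[U>u_0]\le1/4$, and then $\theta>0$ with $d(e^{\theta u_0}-1)\le1/4$. The inequality gives $h\le e^{h/4}$, so $h\neq2$. As $h$ is continuous and $h(0)=1$, we get $\Ex e^{\theta U}\le2$. By the same inequality, a finite exponential moment of order $\theta$ yields all orders below $2\theta$. Now iterate.
\end{proof}
\medskip

The local limit of the formula is a tree. Each variable has a Poisson($d$) number of child clauses of each sign, and each clause has $k-1$ child variables with random signs. Give each variable a survey, which refers to its literal in the parent clause (the positive literal at the root). By Kolmogorov extension we can do this so that the surveys at each depth are independent samples from $\mu$, independent of the tree above, and \eqref{eq:sp} holds everywhere. The first list comes from the child clauses containing the negated literal.

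\begin{definition}{\rm
Cut the tree at depth $R$. Independently for each leaf, with probability equal to its survey, require its literal to be false. Condition on satisfiability. Give each variable of depth less than $R$ its forced value, or $\ast$ if it is not forced. We write $\nu$ for the resulting law of the tree with its partial assignment.}
\end{definition}

On a tree, forced values are found by unit propagation, so every assigned variable is supported. A clause \emph{warns} its parent if all its child literals are forced false from below. Equation \eqref{eq:sp} says that a subtree, conditioned on being satisfiable, forces its top literal false with probability equal to its survey. So the definition is consistent as $R$ varies. For the same reason, given the tree and surveys, the bits ``forced false'' and ``warns'' that enter any finite subtree containing the root are independent bits conditioned on its satisfiability.

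Enumerate the finite balls that occur under $\nu$, up to renaming and negating variables. A ball records the partial assignment and the degrees of all its variables. For a formula $F$ and a partial assignment $\tau$, let $\dist(F,\tau)$ be a weighted sum of the absolute differences between the frequencies of these balls in $(F,\tau)$ and their probabilities. A variable lies in boundedly many balls of a given type. We can thus choose positive weights so that $\dist\le1$, and so that adding a clause or changing a value of $\tau$ changes $n\dist$ by at most $1$. A sequence $(F,\tau)$ is \emph{typical} if $\dist(F,\tau)\to0$. Put
\[
G(F,\sigma)=n\min_{\tau\le\sigma}\dist(F,\tau).
\]

\begin{definition}{\rm
Fix $(F,\tau)$. A member $v$ of a set $W$ of assigned variables is \emph{released} if every clause supporting $v$ contains another member of $W$.

A literal is \emph{$0$-safe} if it is true. A literal $\ell$ is \emph{$(T+1)$-safe} if it is true, or if its variable is starred and every clause containing $\neg\ell$ contains another literal that is $T$-safe. A variable is \emph{$T$-loose} if both its literals are $T$-safe.}
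\end{definition}

\section{Proof of the main theorem}

We first state six lemmas and deduce the theorem from them. Let $F^*$ have a Poisson($\alpha_sn$) number of clauses, each made of $k$ independent uniform literals. Let $V(\sigma)$ be the number of its clauses that $\sigma$ violates.

\begin{lemma}\label{lem:local}
For every $\gamma>0$ there is $B$ such that, with high probability, $G(F^*,\sigma)\le\gamma n+BV(\sigma)$ for all $\sigma\in\{0,1\}^n$.
\end{lemma}

The spread of erasures is governed by the following matrices, indexed by $0,1,2,\dots$:
\[
P_{rj}=\binom rj\Ex\big[\pi^{j+1}(1-\pi)^{r-j}\big],\qquad K=P^{\mathsf T}P,\qquad
D={\rm diag}(D_j),\quad D_j=(k-1)d\,m_{j+1}^{k-2}.
\]
Let $\lambda$ be the norm of $A=D^{1/2}KD^{1/2}$ on $\ell^2$.

\begin{lemma}\label{lem:stable}
We have $\lambda<1$, $m>0.4$ and $me^c>k-2$.
\end{lemma}

The next two lemmas rest on Lemma~\ref{lem:stable}. Call a formula \emph{$(\beta,\kappa)$-sparse} if for every set of $s\le\kappa n$ variables, at most $(1+\beta)s$ clauses contain two or more of them.

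\begin{lemma}\label{lem:gap}
There is $\beta>0$ such that the following holds for every $\kappa>0$. Let $(F,\tau)$ be a typical sequence of $(\beta,\kappa)$-sparse formulas. If $W$ is a set of at most $\kappa n$ assigned variables, all but $o(n)$ of them released, then $|W|=o(n)$.
\end{lemma}

\begin{lemma}\label{lem:loose}
Under $\nu$, the probability that the root is starred and not $T$-loose tends to $0$ as $T\to\infty$.
\end{lemma}

Choose $\kappa$ so that $F^*$ is $(\beta,\kappa)$-sparse with high probability. This is possible because the expected number of offending sets of size $s$ is at most $\binom ns(Cs/n)^{\lfloor(1+\beta)s\rfloor+1}$. From now on ``cluster'' means $\kappa$-cluster. The last two lemmas serve only for part (c), and the proof of the second uses parts (a) and (b).

\begin{lemma}\label{lem:endo}
The survey at the root is almost surely a function of the signed tree.
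\end{lemma}

\begin{lemma}\label{lem:count}
For every $x\in(0,1)$ there is $\varepsilon>0$ such that, at each density $\alpha\in(\alpha_s-\varepsilon,\alpha_s)$, with high probability $x\log N\le(\Sigma(\alpha)+o(1))n$.
\end{lemma}

\paragraph{Proof of (a) and (b).}
A random formula $F$ of density $\alpha\in(\alpha_s-\varepsilon,\alpha_s)$ can be obtained, with high probability, by deleting at most $2\varepsilon n$ clauses from $F^*$, including those with a repeated variable. By Lemma~\ref{lem:local}, the maximum of $G(F,\sigma)/n$ over its solutions is as small as we wish when $\varepsilon$ is small. So it suffices to consider a deterministic sequence of sparse formulas on which this maximum tends to $0$, and to prove the assertions with $o(n)$ in place of $\delta n$.

We make three observations about a typical $\tau$.

(i) \emph{If we star $o(n)$ variables of $\tau$ and whiten, only $o(n)$ variables are lost.} The lost set grows one variable at a time, and all its members except the initial ones are released. By Lemma~\ref{lem:gap} it cannot reach size $\lfloor\delta n\rfloor$ for any fixed $\delta\in(0,\kappa)$.

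(ii) \emph{If $\sigma\ge\tau$ is a solution and $v$ is $T$-loose with a tree as its $(T+1)$-ball, then $v$ can be changed by single flips inside that ball, through solutions.} To make a $T$-safe literal $\ell$ true, first make a $(T-1)$-safe literal true in each clause containing $\neg\ell$. These tasks involve disjoint subtrees, so induction applies.

(iii) \emph{Any two solutions above $\tau$ are joined by single flips and one jump of length $o(n)$.} Regard the variables assigned in $\tau$ as fixed. In round $t=1,\dots,T$, take each unfixed variable that has a $t$-safe literal and fix that literal to be true, preferring the positive one. After round $t$, every clause containing a $t$-safe literal $\ell$ has a fixed true literal. Indeed, if $\ell$ was fixed false then $\neg\ell$ is $t$-safe, so the clause contains a $(t-1)$-safe literal and induction applies. Hence each flip preserves satisfaction. The fixed values depend only on $\tau$. By Lemma~\ref{lem:loose}, the fraction of variables left unfixed is arbitrarily small for large $T$.

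Now let $\sigma$ be a solution and $\tau\le\sigma$ typical. By (i), the core of $\sigma$ contains all but $o(n)$ values of $\tau$. Single flips preserve the core, so by (ii) and Lemma~\ref{lem:loose} it contains only $o(n)$ other values. Thus \emph{every core is typical}. The root is assigned under $\nu$ with probability $2m$, which proves (a).

Let $\sigma,\sigma'$ be solutions with cores $\omega,\omega'$, and put
\[
W_1=\{v:\omega_v\ne\ast,\ \sigma'_v\ne\omega_v\}\ \subseteq\ W_2=\{v:\omega_v\ne\ast,\ \omega'_v\ne\omega_v\}.
\]
In each set every member is released with respect to $\omega$. If the cores differ in at most $\kappa n$ places, Lemma~\ref{lem:gap} applied to $W_2$, and symmetrically, shows that they differ in $o(n)$ places. So this relation between solutions is an equivalence. If $\sigma,\sigma'$ are at distance at most $\kappa n$, then $|W_1|=o(n)$. Starring $W_1$ in $\omega$ and using (i) and (a), we see that they are equivalent. Conversely, equivalent solutions are joined by steps of length $o(n)$, by (iii) applied to the common part of their cores. Hence the equivalence classes are both the $\delta$-clusters and the $\kappa$-clusters.

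Finally, fix $\sigma$ and form the union of the sets $W_1$ over its cluster, adding one set at a time. Every member of a partial union is released, and each step adds $o(n)$ variables. By Lemma~\ref{lem:gap} the whole union has size $o(n)$. So all but $o(n)$ of the variables assigned in $\omega$ are frozen. By (ii), only $o(n)$ others are. This proves (b).

\paragraph{Proof of (c).}
The upper bound follows from Lemma~\ref{lem:count} and $\Sigma'(\alpha_s)=-S$.

For the lower bound, call the $R$-ball around a literal, without the partial assignment, its \emph{type}. By Lemma~\ref{lem:endo} and martingale convergence, the $\nu$-probability that a literal is false given its type converges to its survey as $R\to\infty$. We can therefore choose $R$ and a number $p\ge0$ for each type as follows. Only finitely many $p$ are non-zero, each of these is strictly below that conditional probability, and $-\Ex\log(1-p_1\cdots p_k)>(1-\delta/3)S$ for independent types.

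Cores are typical and almost entirely frozen. So for small $\varepsilon$, in every cluster, a fraction exceeding $p$ by a fixed margin of the literals of each of these types is frozen false. Add clauses up to density $\alpha_s-\delta(\alpha_s-\alpha)/3$, and reveal only the types of their literals. A given cluster then retains a solution with probability at most $\prod(1-p_1\cdots p_k)$, the product being over the new clauses. By the law of large numbers, with high probability this is at most $\exp(-(1-\delta/3)^2S(\alpha_s-\alpha)n)$. The enlarged formula is satisfiable with high probability, so the union bound gives the lower bound on $N$. \hfill\rule{2mm}{2mm}

\subsection{The interpolation}

We use the method of \cite{FL,PT} in the zero temperature form found in \cite{Vor}. A \emph{system} is a finite measure on states $\xi$, with an energy $H_\xi:\{0,1\}^n\to(-\infty,\infty]$ for each state. Put $\ZZ=\int e^{-\min H_\xi}\,d\xi$, and let $\ip\cdot$ average over independent states drawn with weights $e^{-\min H_\xi}/\ZZ$.

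Fix $y>0$ and write $\bar y=1-e^{-y}$. Adding a clause raises by $y$ the energy of the assignments that violate it. A \emph{field} consists of a uniform literal $\ell$ and a product $\eta$ of $k-1$ independent surveys. Adding it extends the state by a coin that is on with probability $\eta$. When the coin is on, the energy rises by $y$ if $\ell$ is false.

Let $\Delta_\ell$ be the increase in $\min H_\xi$ when $\ell$ is required to be true. Give each sampled state an independent $u\in(0,y)$ with density $e^{-u}/\bar y$, and set $X_\ell=\mathbf 1\{\Delta_\ell>u\}$. A new clause raises the minimum by $\min(y,\Delta_{\ell_1},\dots,\Delta_{\ell_k})$. So it multiplies $\ZZ$ by $1-\bar y\ip{X_{\ell_1}\cdots X_{\ell_k}}$. A new field multiplies $\ZZ$ by $1-\bar y\eta\ip{X_\ell}$.

At time $t\in[0,1]$ take a formula $F_t$ with Poisson($t\alpha n$) clauses of independent literals, and Poisson($(1-t)k\alpha n$) fields. Define
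\[
\psi(t)=\tfrac1n\Ex\log\ZZ_t-(1-t)(k-1)\alpha\Ex\log(1-\bar yq_1\cdots q_k).
\]
Let $Q_r$ be the fraction of literals with $X_\ell=1$ in each of $r$ sampled states. Differentiating the Poisson means and expanding the logarithms gives
\begin{equation}\label{eq:der}
-\psi'(t)=\Err(t):=\alpha\sum_{r\ge1}\frac{\bar y^r}{r}\Ex\big\langle Q_r^k-kQ_rm_r^{k-1}+(k-1)m_r^k\big\rangle .
\end{equation}
Each bracketed polynomial is non-negative and vanishes only at $Q_r=m_r$. Also $\Var\log\ZZ_t=O(n)$ for fixed $y$, by the Poincar\'e inequality.

The \emph{plain} system is built from a single state with zero energy. At $t=0$ its variables decouple, so $\psi(0)$ is a number $\Sigma_y(\alpha)$ independent of $n$. By monotone convergence $\Sigma_y(\alpha)\to\Sigma(\alpha)$ as $y\to\infty$.

We also need the two-level bound. Let $\rho$ be a random probability measure on $[0,1]$. In $Z$ and $Z_{\rm cl}$, replace each input survey by a variable $Y$ drawn from its own independent copy of $\rho$. Let $\Ex'$ average over the $Y$'s only. Then, whenever the terms are finite,
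\begin{equation}\label{eq:two}
\Phi(x):=\Ex\log\Ex'Z^x-(k-1)\alpha_s\Ex\log\Ex'Z_{\rm cl}^x\ge0\qquad(0<x\le1).
\end{equation}
To see this, use the $Y$'s in the fields and interpolate $\log\Ex'\ZZ^x$ in place of $\log\ZZ$. Both $1-(1-a)^x$ and $-\log(1-a)$ have non-negative Taylor coefficients. After expansion, minus the derivative is a positive combination of terms $Q^k-kQR^{k-1}+(k-1)R^k\ge0$. Here $R=\Ex\prod_i\Ex'Y^{r_i}$, and $Q$ is defined from $\sum_ir_i$ states as before. The value at $t=1$ is $-xy\Ex\min V/n$, which tends to $0$ by Theorem~\ref{thm:AV}. The value at $t=0$ tends to $\Phi(x)$ as $y\to\infty$.

\subsection{The local structure of all solutions: Proof of Lemma \ref{lem:local}}

The variable $M_B=\max_\sigma(G(F^*,\sigma)-BV(\sigma))/n$ decreases in $B$ and has variance $O(1/n)$ for fixed $B$. So if the lemma fails, there is $\gamma>0$ such that $\Ex M_B\ge\gamma$ along a subsequence of $n$, for some $B=B_n\to\infty$. Let $y\to\infty$ and $\theta\to0$ so slowly that $y/\theta\le B$ and $\Sigma_y(\alpha_s)=o(\theta)$.

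Take the plain system at density $\alpha_s$ and subtract $\theta G(F_t,\sigma)$ from its energy. Call the resulting function $\psi_\theta$. A clause changes $G$ by at most one, so \eqref{eq:der} holds up to an error $\alpha_s\theta$. Since $\psi_\theta(0)=o(1)$ and $\psi_\theta(1)\ge\theta\gamma$, we have $\int_0^1\Err\to0$. Choose $t\to1$ with $(1-t)n\to\infty$ and $\Err(t)\to0$. Let $\sigma_\xi$ minimize $H_\xi$ at time $t$. By Jensen's inequality,
\[
\theta\gamma\le\psi_\theta(t)+(1-t)\alpha_s\theta\le\psi_0(t)+\frac\theta n\Ex\ip{G(F_t,\sigma_\xi)}+o(\theta).
\]
As $\psi_0(t)\le\Sigma_y(\alpha_s)=o(\theta)$, we get a contradiction once we show that $\Ex\ip{G(F_t,\sigma_\xi)}=o(n)$.

Limits below are in probability over the system, the sampled states, and a fixed number of fresh uniform literals $\ell_1,\dots,\ell_p$. From $\Err(t)\to0$ we know that $Q_r\to m_r$ for every $r$.

\emph{Step 1: each $\Delta_\ell$ is very small or very large.} The quantity $Q_1$ is monotone in $u$, and the limiting density of $u$ is positive everywhere. So for every fixed $a>0$, the fraction of literals with $\Delta_\ell>a$ tends to $m$.

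\emph{Step 2: cheap literals can be made true together.} Let $\Delta_{[p]}$ be the cost of making all of $\ell_1,\dots,\ell_p$ true. We claim that $\Delta_{[p]}\to0$ on the event that all $X_{\ell_i}=0$. The case $p=1$ is Step 1.

For the induction, add fields at $\ell_1,\dots,\ell_{p-1}$. Since $(1-t)n\to\infty$, this changes the law of the system by $o(1)$ in total variation, so Step 1 holds for the new costs $\Delta'$. Consider an old state with $\Delta_{[p-1]}\le a$, extended by turning all new coins on. Its probability is at least $e^{-a}\prod\eta$ times its old probability, and the $\eta$'s are independent with positive mean. Hence in these states the set $\{\ell:\Delta'_\ell>a\}$ has density $m+o(1)$. It contains $\{\ell:\Delta_\ell>2a\}$, which has the same limiting density. So all but $o(n)$ of the literals with $\Delta_\ell\le2a$ have $\Delta'_\ell\le a$. If $\ell_p$ is one of them and $2a<y$, then $\Delta_{[p]}\le2a$.

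\emph{Step 3: independence.} Put $\hat q_\ell=\ip{X_\ell}$. The average of $\hat q_\ell^{\,r}$ over literals is $\ip{Q_r}$, so the $\hat q_{\ell_i}$ converge to independent samples from $\mu$. Moreover
\[
\Ex\Big(\Big\langle\prod_iX_{\ell_i}\Big\rangle-\prod_i\hat q_{\ell_i}\Big)^2\to m_2^p-2m_2^p+m_2^p=0,
\]
because $Q_2\to m_2$. The same holds for every subset of the literals. So under $\ip\cdot$ the $X_{\ell_i}$ are asymptotically independent.

\emph{Step 4: the local law.} Let $\tau_\xi$ make $\ell$ false when $\Delta_\ell>1$, and star the remaining variables. Then $\tau_\xi\le\sigma_\xi$. Condition the $R$-balls of two uniform variables to form a given forest. With high probability no field touches it. The number of isolated variables is concentrated and linear in $n$. So by the Mecke formula, the conditioned system can be generated as follows, up to $o(1)$ in total variation. Sample an unconditioned system. Place the interior variables of the forest on isolated variables and its leaf literals on uniform literals $\ell_i$. Then add its clauses.

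Adding these clauses and changing the interior values alters $\theta G$ by $o(1)$. By Steps 1 and 2, the minimum energy changes by $o(1)$ if the forest is satisfiable with the literals having $X_{\ell_i}=1$ set false. Otherwise its increase tends to infinity. The same holds with the value of one interior variable prescribed. Thus the new law of the state is asymptotically the old law conditioned on satisfiability. This event has $\ip\cdot$-probability at least $\prod_i(1-\hat q_{\ell_i})-o(1)$, so negligible events stay negligible. On the interior, $\tau_\xi$ records the forced values.

By Step 3, the two labelled balls converge to independent samples from $\nu$. Chebyshev's inequality now gives $\Ex\ip{\dist(F_t,\tau_\xi)}\to0$, as required.

\subsection{Erasures are subcritical: Proof of Lemma \ref{lem:stable}}

The columns of $P$ sum to $1$ and its rows to $e^{-c}$. So the rows of $K$ sum to $e^{-c}$, and $\|K\|\le e^{-c}$. Since $\sum_jD_j<\infty$, the operator $A$ is compact and positive semidefinite. Expanding $Z^{-j-1}$ as a binomial series shows that, for any function $w\ge0$ of the first list,
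\begin{equation}\label{eq:P}
\Ex[w\pi'q^j/Z]=\sum_rP_{rj}\Ex[w(1-\pi)^r].
\end{equation}
Similarly, if $Z_{\eta,\eta'}$ is $Z$ with $\eta$ appended to the first list and $\eta'$ to the second, then
\begin{equation}\label{eq:K}
\Ex[\pi\pi'/Z_{\eta,\eta'}]=\sum_{i,j}K_{ij}\eta^i\eta'^j .
\end{equation}
Here $\pi,\pi'$ omit the appended entries.

We identify a finite measure $\phi$ on $[0,1]$ with its moments $\phi_0,\phi_1,\dots$. Let $Q$ be a product of $k-2$ surveys, and let $Z_\eta,q_\eta$ denote \eqref{eq:sp} with $\eta$ appended to the first list. Define a measure $M\phi$ by
\[
\int f\,d(M\phi)=(k-1)d\int\Ex\Big[\frac{Q\pi\pi'}{Z_{Qx}}f(q_{Qx})\Big]\phi(dx).
\]
By \eqref{eq:P}, $M$ acts on moments as $KD$. Consequently
\begin{equation}\label{eq:mass}
(M^L\phi)_0\le C\lambda^L\phi_0 .
\end{equation}

\emph{Step 1: a perturbation.} Let $\varphi\ge0$ be a random variable defined together with a survey $q$, and suppose $t\varphi\le\min(q,1-q)$. Apply \eqref{eq:two} to
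\[
\rho=(1-q)\delta_0+q\delta_1+t\varphi\,\zeta,\qquad \zeta=\delta_{2/3}-\tfrac13\delta_0-\tfrac23\delta_1 .
\]
The signed measure $\zeta$ has mass and mean zero. As $Z$ and $Z_{\rm cl}$ are multilinear in their inputs, $\Phi(1)=\Sigma(\alpha_s)=0$. So the left derivative at $1$ is non-positive. Each term of $\Phi$ is an average of convex functions of $x$, so we may differentiate inside. With $\Lambda(z)=z\log z$ we get
\begin{equation}\label{eq:info}
\mathcal F:=\Ex\frac{\Ex'\Lambda(Z)}{\Ex'Z}-(k-1)\alpha_s\Ex\frac{\Ex'\Lambda(Z_{\rm cl})}{\Ex'Z_{\rm cl}}\le0 .
\end{equation}
The denominators do not depend on $t$. To expand the numerators, put
\[
\phi_j=\Ex[\varphi q^j],\qquad I_r=\sum_j\phi_j^rm_{j+1}^{k-r},\qquad e_r=\int\Lambda(1-Y_1\cdots Y_r)\,d\zeta^{\otimes r}.
\]
The last expectation in \eqref{eq:info} equals $\sum_r\binom kr t^re_rI_r$.

In the first expectation, each term of the expansion integrates some inputs against $\zeta$ and makes the others Bernoulli. Call a clause \emph{perturbed} if it has an input of the first kind. All its Bernoulli inputs must equal $1$, since $\zeta$ has mass zero. The weighted intensity of $\eta$ for clauses with $r$ such inputs is $t^r$ times the measure $g^{(r)}$ with moments
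\[
g^{(r)}_j=d\binom{k-1}r\phi_j^rm_{j+1}^{k-1-r}.
\]
Write $g=g^{(1)}=D\phi$. By the Mecke formula and the fixed point property, the terms with one perturbed clause sum to $k\alpha_s\sum_r\binom{k-1}rt^re_rI_r$.

Suppose that several clauses are perturbed. If an unperturbed clause warns, then $Z$ is zero or a product of factors from separate clauses. In the latter case $\Lambda(Z)$ is a sum of terms, each multilinear in the inputs of all but one clause, so its integral vanishes. The surviving terms thus have no unperturbed warning, and have perturbed clauses in both lists. Their weights are given by \eqref{eq:K}, with $1-\eta$ and $1-\eta'$ the products over the perturbed clauses. That kernel is at most $1/(1-\eta)$. So the terms of order $i$ and higher sum to $O(t^i)$, provided $\sum_j\phi_j$ stays bounded.

On collecting terms the first order cancels, and
\begin{equation}\label{eq:second}
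\mathcal F=t^2e_2\,(g^{\mathsf T}Kg-g^{\mathsf T}\phi)+O(t^3).
\end{equation}
For $k=3$ the error term is
\begin{equation}\label{eq:third}
t^3\Big(\alpha_se_3\sum_j\phi_j^2\big(3(Kg)_j-2\phi_j\big)+e_*\sum_j(Kg)_j\iint(\eta+\eta'-\eta\eta')^j\,dg\,dg\Big)+O(t^4),
\end{equation}
where $e_*=\int\Lambda(1-(Y_1+Y_2-Y_1Y_2)Y_3)\,d\zeta^{\otimes3}$. The constants are
\begin{align*}
e_2&=\Lambda(\tfrac59)-\tfrac43\Lambda(\tfrac13)>0,\\
e_3&=\Lambda(\tfrac{19}{27})-2\Lambda(\tfrac59)+\tfrac43\Lambda(\tfrac13)>-0.083,\\
e_*&=\Lambda(\tfrac{11}{27})-\tfrac23\Lambda(\tfrac59)-\tfrac49\Lambda(\tfrac13)>0.0146 .
\end{align*}

\emph{Step 2: $\lambda\le1$.} Define numbers $N_L$ at the variables of the tree by $N_0=1$ and
\[
N_{L+1}=\sum_bp_b\sum_{j\in b}N_L(j),\qquad p_b=\frac{\eta_b\prod_{b'\ne b}(1-\eta_{b'})}{1-\pi}.
\]
Here $b,b'$ run over the first list, $j$ runs over the children of $b$, and $0/0=0$. Note that $\sum_bp_b\le1$ and $qp_b\le\eta_b$. By the Mecke formula, the measures $\phi^L=\Ex[qN_L;\,q\in\cdot\,]$ satisfy $\phi^{L+1}=M\phi^L$.

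The vector $\phi^0$ is positive, and $A$ has a non-negative top eigenvector. By compactness, $\lambda^{-L}D^{1/2}\phi^L$ converges geometrically in $\ell^2$ to a non-zero limit. Applying $KD^{1/2}$, we see that $\lambda^{-L}\phi^L$ converges geometrically in $\ell^2$ to a non-zero, non-negative, non-increasing vector $\phi^*$ with $KD\phi^*=\lambda\phi^*$. For $t<1$ take
\[
\varphi=qN_L\,\mathbf 1\{N_L\le t^{-3/4},\ 1-q\ge t^{1/4}\},
\]
which satisfies $t\varphi\le\min(q,1-q)$. Suppose $\lambda>1$. Fix $L$ large and let $t\to0$. The coefficient of $t^2$ in \eqref{eq:second} then has a positive limit, contradicting \eqref{eq:info}.

\emph{Step 3: bounds on $m$ and $c$, and the case $k\ge4$.} We have $K_{00}=1-2m\ge P_{00}^2=e^{-2c}$. The inequality $D_0K_{00}\le\lambda\le1$ reads
\begin{equation}\label{eq:mc}
(k-1)c(1-2m)\le m .
\end{equation}
It follows that $4c\le e^{2c}-1$, so $c>0.6$.

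For $k=3$ we have $6.4<d<6.401$. Then $c=dm^2$ gives $m>0.3$, and $2dm(1-2m)\le1$ gives $m>0.4$. Hence $c>1.024$ and $me^c>1.11$.

For $k\ge4$, \eqref{eq:mc} gives $c\,(2+1/((k-1)c))^{k-1}\ge d$, and the left side increases for $c\ge1/2$. For $k=4$ it is below $19.8<d$ at $c=1.92$. For $k\ge5$ its value at $c=k/2$ is at most $k2^{k-2}e^{1/k}<0.62\,k2^{k-1}<d$. So $c>1.92$ and $c>k/2$ respectively. In both cases
\begin{equation}\label{eq:k4}
e^c-1>(k-1)c,\qquad m>0.4,\qquad me^c>k-2 .
\end{equation}

Next put $b_j=e^c(1-e^{-c_{j+1}})$. We claim that, for all $k\ge3$,
\begin{equation}\label{eq:schur}
(Kb)_j\le m_{j+1}.
\end{equation}
Let each entry $\eta$ of a list hit each of the points $0,\dots,r$ independently with probability $\eta$. All points are hit with probability $\Ex(1-\pi)^{r+1}$. The entries that miss $0$ leave exactly $j$ other points unhit with probability $e^cP_{rj}$. Independently, with probability $1-e^{-c_{j+1}}$, some single entry hits $0$ and these $j$ points. So $(Pb)_r\le\Ex(1-\pi)^{r+1}$, and \eqref{eq:P} with $w=1-\pi$ gives the claim.

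By the Schur test with the vector $D^{-1/2}b$, we have $\lambda\le\sup_j\varrho_j$, where
\[
\varrho_j=\frac{D_jm_{j+1}}{b_j}=\frac{(k-1)e^{-c}c_{j+1}}{1-e^{-c_{j+1}}}\le\frac{(k-1)c}{e^c-1}.
\]
Together with \eqref{eq:k4}, this proves the lemma for $k\ge4$.

\emph{Step 4: $\lambda\ne1$ for $k=3$.} Suppose $\lambda=1$. By Jensen's inequality, $N_{L+1}^2\le\sum_bp_b(\sum_{j\in b}N_L(j))^2$. So the measure $\Ex[qN_{L+1}^2;q\in\cdot\,]$ is at most the image under $M$ of its predecessor, plus a measure of mass at most $2d(\phi^L_0)^2$. By \eqref{eq:mass}, $\Ex[qN_L^2]=O(L)$.

Take $L=\lceil\log^2t\rceil$. By the Markov and Cauchy--Schwarz inequalities and Lemma~\ref{lem:mom}, the truncation in $\varphi$ removes mass $O(t^{2/3})$. Hence $\sup_j|\phi_j-\phi^*_j|=O(t^{2/3})$. Also $\sum_j\phi_j\le e^{-c}\sum_jD_j\phi_j^{L-1}$ is bounded. The vector $\phi^*$ lies in the kernel of the quadratic form in \eqref{eq:second}, so that term is $O(t^{2+4/3})$. In \eqref{eq:third} use $(\eta+\eta'-\eta\eta')^j\ge\eta^j+\eta'^j-\eta^j\eta'^j$. Divide \eqref{eq:info} by $t^3$ and let $t\to0$. Writing now $\phi=\phi^*$ and $g=D\phi$, so that $Kg=\phi$, we obtain
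\begin{equation}\label{eq:cubic}
0.0146\sum_j\phi_jg_j(2g_0-g_j)\le0.083\,\alpha_s\sum_j\phi_j^3 .
\end{equation}
This is homogeneous, so we scale to $\phi_0=1$.

We claim that $g\le u b$, where $u=\frac43de^{-c}$. By concavity, $1-e^{-dx^2}\ge\frac32x$ on $[0.32,0.5]$. As $\phi_j\le1$, the claim holds at every $j$ with $m_{j+1}\ge0.32$. At all other $j$ we have $c_{j+1}<0.656$, so $\varrho_j<0.99$. Let $v=(g-ub)_+$. By \eqref{eq:schur}, $\phi_j\le um_{j+1}+(Kv)_j$. So $v_j\le D_j(Kv)_j$ wherever $v_j>0$, and
\[
\sum_jm_{j+1}v_j\le0.99\sum_jb_j(Kv)_j\le0.99\sum_jm_{j+1}v_j<\infty .
\]
Thus $v=0$. In particular $\phi_j\le um_{j+1}$, that is, $g_j\ge\frac32e^c\phi_j^2$.

Now $g_j\le g_0=3\alpha_sm$ and $g_0^2=6\alpha_sc$. If $g_j\ge0.8g_0$, then $g_j(2g_0-g_j)\ge0.96g_0^2>5.8\alpha_s\phi_j^2$. Otherwise $g_j(2g_0-g_j)\ge1.2g_0g_j\ge5.4me^c\alpha_s\phi_j^2\ge5.8\alpha_s\phi_j^2$. Since $5.8\times0.0146>0.083$, this contradicts \eqref{eq:cubic}.

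\subsection{Released sets are small: Proof of Lemma \ref{lem:gap}}

An interior variable $v$ of a path is a \emph{link} if one of its two clauses on the path is the only clause supporting $v$, and the other supports the next variable of the path on that side. We first show that paths made mostly of links are rare under $\nu$.

Fix the tree, its surveys, and a path from the root. Suppose that a run of $s$ consecutive variables consists of links. Each has opposite signs in its two path clauses and receives no warning from off the path. Also, all off-path literals in the $s+1$ adjacent clauses are forced false. Before conditioning on satisfiability, these requirements on the entering bits have probability at most $\prod_{i\le s}Q_i\pi_i\pi_i'$, with the run numbered from either end.

Condition on all the other bits entering the path. They affect the run only by forcing false the path literal in its first or last clause. If both are forced, the requirements contradict satisfiability. Otherwise the probability of satisfiability is at least its value with exactly one end forced. Numbering from that end, this value is $\prod_iZ_{\eta_i}$, where $\eta_1=Q_1$ and $\eta_{i+1}=Q_{i+1}q_{\eta_i}$. So the conditional probability that the run consists of links is at most the sum, over the two directions, of $\prod_iQ_i\pi_i\pi_i'/Z_{\eta_i}$.

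This bound involves only the surveys beside the run, so the bounds for separated runs multiply and are independent. Each has mean $2((k-1)d)^{-s}(M^s\delta_1)_0$. The expected number of paths of length $L$ is $(2(k-1)d)^L$, and each sign condition has probability $1/2$. By \eqref{eq:mass}, the expected number of paths of length $L$ with links outside $i$ prescribed positions is at most $C^{i+1}\lambda^{L}$. Since $\lambda<1$, there is $\beta\in(0,1/4)$ for which the expected number with at most $12\beta L$ non-links tends to $0$ as $L\to\infty$.

In $(F,\tau)$, call a variable \emph{$L$-bad} if such a path starts there or if its $(L+1)$-ball is not a tree. By typicality, the fraction of $L$-bad variables tends to $0$ as $n\to\infty$ and then $L\to\infty$.

Let $E$ consist of the members of $W$ that are unreleased or unsupported, so $|E|=o(n)$. Call $v\in W\setminus E$ a \emph{junction} if it has at least two supporting clauses. Choose two supporting clauses for each junction, and the unique one for every other member of $W\setminus E$. Through each chosen clause draw an arc from another member of $W$ to the supported variable. Distinct arcs use distinct clauses.

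Let $\Gamma$ be the 2-core of this multigraph, ignoring directions, and let it have $n'$ vertices. We show that $n'=o(n)$. We may assume $n'\ge|E|/\beta$. By sparsity $\Gamma$ has at most $(1+\beta)n'$ edges. So at most $6\beta n'$ half-edges lie at vertices of degree three or more.

If a vertex of $\Gamma$ has lost an incoming arc, that arc comes from a pendant tree. This tree contains a vertex of in-degree zero, which is in $E$. So at most $|E|$ vertices of $\Gamma$ lie in $E$ or have lost an incoming arc. Counting in-degrees, at most $\beta n'+|E|$ of the others are junctions. Every remaining vertex of degree two is a link of any path through it in $\Gamma$. The vertices not covered by this conclusion carry at most $12\beta n'$ of the at least $2n'$ half-edges.

Start a non-backtracking random walk on $\Gamma$ from a uniform directed edge. This walk is stationary, so it meets at most $6\beta L$ non-links on average in $L$ steps. By Markov's inequality, $L$-bad vertices carry at least half of the half-edges. A set of $s$ vertices carries at most $2s+2\beta n'$ half-edges, so at least $n'/4$ vertices are $L$-bad. As $L$ is arbitrary, $n'=o(n)$.

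The whole multigraph has at most $|W|+\beta n'$ arcs, so it has at most $|E|+\beta n'=o(n)$ junctions. Follow arcs backward from any $v\in W$. Either we reach $E$ or a junction within $L$ steps, or $v$ is $L$-bad. In a locally convergent sequence, only $o(n)$ variables lie within distance $L$ of a set of size $o(n)$. Letting $L\to\infty$ gives $|W|=o(n)$.

\subsection{Starred variables are loose: Proof of Lemma \ref{lem:loose}}

Given a subtree and its surveys, let $f^T$ be the probability that, in this subtree alone, the top variable is starred and its literal is not $T$-safe. If a variable is starred, then a child of it that is not forced from below is starred too. Therefore
\[
f^0=\frac{\pi\pi'}Z,\qquad f^{T+1}=\frac{(\pi-\tilde\pi)\pi'}Z,\qquad
\tilde\pi=\prod_b(1-\tilde\eta_b),\qquad\tilde\eta_b=\prod_{i\in b}(q_i+f_i^T),
\]
where $b$ runs over the first list. Put $\phi^T_j=\Ex[f^Tq^j]$ and
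\[
g_j=d\Ex[(\tilde\eta-\eta)\eta^j]=d\big((m_{j+1}+\phi_j^T)^{k-1}-m_{j+1}^{k-1}\big).
\]
With $u_b=(\tilde\eta_b-\eta_b)/(1-\eta_b)$, we have $\pi-\tilde\pi=\pi\int_0^1\sum_bu_b\prod_{b'\ne b}(1-su_{b'})\,ds$. The Mecke formula gives
\[
\Ex[(\pi-\tilde\pi)(1-\pi)^r]=d\int_0^1\Ex\Big[(\tilde\eta-\eta)\,\pi\,(1-\pi+\pi\eta)^r\prod_b(1-su_b)\Big]ds .
\]
After weighting by $\pi$, the list is still Poisson. The last product is a decreasing function of it, with mean $e^{-sg_0}$, and $(1-\pi+\pi\eta)^r$ is increasing. By Harris's inequality, the right side is at most $(Pg)_r\int_0^1e^{-sg_0}ds\le(Pg)_r/(1+g_0/2)$. So \eqref{eq:P} gives $(1+g_0/2)\,\phi^{T+1}\le Kg$.

The vectors $\phi^T$ decrease to a limit $\phi$, which is summable because $\phi_j^0=K_{0j}$. With $g$ now computed from $\phi$, we have $(1+g_0/2)\phi\le Kg$. Suppose $\phi_0>0$, and put $a=g_0/\phi_0-D_0$. Both $m_{j+1}$ and $\phi_j$ decrease in $j$, so $g\le(D+a)\phi$. Taking the inner product with $(D+a)\phi$ yields
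\[
1+g_0/2\le\|K^{1/2}(D+a)K^{1/2}\|\le\lambda+ae^{-c}.
\]
But $\binom{k-1}i\le\frac{k-2}2\binom{k-1}{i-1}$ for $i\ge2$, so $a\le(k-2)g_0/(2m)$. By Lemma~\ref{lem:stable}, the right side is less than $1+g_0/2$. Hence $\phi_0=0$. The probability in the lemma is at most $2\phi^T_0$, so it tends to $0$.

\subsection{The tree determines the surveys: Proof of Lemma \ref{lem:endo}}

Apply \eqref{eq:two} with $\rho$ the conditional law of $q$ given the tree, and expand at $x=0$. The first order term is $x\Sigma(\alpha_s)=0$. Since $Z\le1$, the second derivative of $\log\Ex'Z^x$ is at most $\Ex'\log^2Z$, which is integrable by Lemma~\ref{lem:mom}. The same applies to $Z_{\rm cl}$. By dominated convergence,
\begin{equation}\label{eq:var}
(k-1)\alpha_s\Ex\Var'\log Z_{\rm cl}-\Ex\Var'\log Z\le0 .
\end{equation}

For $r,s\ge1$, let $C(r,s)$ be the expected conditional covariance of $q^r$ and $q^s$ given the tree. Given the tree, the root survey is a function of the independent surveys at depth one. Its orthogonal (Hoeffding) decomposition gives $C=\sum_{i\ge1}C_i$, where the positive semidefinite matrix $C_i$ comes from the components depending on $i$ inputs. Put $C'=\sum_{i\ge2}C_i$ and $\Gamma_0(r,s)=m_{r+s}-C(r,s)$. Note that $\Gamma_0\succeq(m_rm_s)_{r,s}$.

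Couple a survey with a copy by keeping it with probability $u$, and otherwise resampling it given its tree. The pair has mixed moments $\Gamma_u=\Gamma_0+uC$. If instead all inputs of the root are coupled in this way, the two outputs have mixed moments $\tilde\Gamma_u=\Gamma_0+\sum_iu^iC_i$. Thus $\Gamma_u-\tilde\Gamma_u\succeq(u-u^2)C'$.

For a function $h$ of independent inputs, let $\partial_jh$ be $h$ minus its average over input $j$. The orthogonal decomposition gives
\[
\Var h=\int_0^1\sum_j\Ex[\partial_jh(Y)\,\partial_jh(Y')]\,du,
\]
where $Y'_j=Y_j$ and the other inputs are coupled as above. If input $j$ belongs to clause $b$, then $\partial_j\log Z=\partial_j\log(1-\eta_bq')$, where $q'$ is the survey computed from the other clauses. Apply the Mecke formula and expand the logarithms. The left side of \eqref{eq:var} becomes
\[
k(k-1)\alpha_s\int_0^1\sum_{r,s}\frac{C(r,s)\,\Gamma_u(r,s)^{k-2}\,(\Gamma_u-\tilde\Gamma_u)(r,s)}{rs}\,du .
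\]
By the Schur product theorem, this is at least a positive multiple of $\sum_{r,s}(m_rm_s)^{k-2}C'(r,s)^2/(rs)$. So $C'=0$.

With probability $de^{-2d}$ the first list has one entry and the second is empty. Then $q$ is a product of $k-1\ge2$ inputs. Hence $C'(1,1)\ge de^{-2d}C(1,1)^{k-1}$. So $C(1,1)=0$, which is the lemma.

\subsection{The number of clusters: Proof of Lemma \ref{lem:count}}

Put $\delta_0=\kappa/16$. Choose $T$ large and then $\varepsilon_0$ small, and let $\alpha>\alpha_s-\varepsilon_0/2$. We run the interpolation at density $\alpha$ from time $t_0=(\alpha_s-\varepsilon_0)/\alpha$, conditionally on the clauses present then. Let $F_0$ consist of those without a repeated variable. By the proof of (a) and (b), the constants can be chosen so that the following hold with high probability.
\begin{itemize}
\item $F_0$ is satisfiable and obeys (a) and (b) with $\delta=\delta_0$.
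\item In every core of $F_0$, all but $\delta_0n$ starred variables are $T$-loose.
\item At any given time $t\ge t_0$, all but $\delta_0n$ variables have as their $(T+1)$-ball in $F_0$ a tree untouched by fields and other clauses.
\end{itemize}

Let $\ZZ^\circ,\psi^\circ$ refer to the plain system with assignments restricted to solutions of $F_0$. Restriction only lowers $\ZZ$. So by \eqref{eq:der} and concentration, with high probability $\psi^\circ(t)\le\Sigma_y(\alpha)+o(1)$ on $[t_0,1]$.

We define a second, \emph{marked} system $\ZZ,\psi$. Let $J=\lfloor bn\rfloor$, where $b>0$ is chosen below. A state now also contains a level $j\in\{0,\dots,J\}$, of weight $2^{xj}$, and a random set of clusters of $F_0$, each marked independently with probability $2^{-j}$. Assignments are restricted to marked clusters. Identity \eqref{eq:der} still applies, and $\psi(t_0)\le\Sigma_y(\alpha)+b+o(1)$.

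Suppose that $\psi(1)>\Sigma_y(\alpha)+\gamma$ for a fixed $\gamma>0$. Since $\psi$ decreases, $\ZZ^\circ_t/\ZZ_t\to0$ in probability at every $t\in[t_0,1]$. We show that this makes $\Err(t)$ large.

For integer $v$ we have $e^{-yv}=\bar y\sum_{E\ge v}e^{-yE}$. So we may add to the state an integer $E$ that bounds the least number of violations, and equals it with conditional probability $\bar y$. Given $E$ and the coins, let $N'$ be the number of clusters of $F_0$ containing an assignment with at most $E$ violations. Summing over levels and marks gives the weight
\[
\sum_{j\le J}2^{xj}\Pr[{\rm Bin}(N',2^{-j})\ge1].
\]
Because $x<1$, the case $N'=1$ contributes $O(\ZZ^\circ_t)$ in total, which is negligible. For $N'\ge2$ put $j^*=\min(J,\lfloor\log_2N'\rfloor)$. The sum is at most $C_x2^{xj^*}$, while $\Pr[{\rm Bin}(N',2^{-j^*})\ge2]\ge1/4$. So with probability at least $1/(4C_x)-e^{-y}-o(1)$, two different marked clusters contain minimizers of the energy.

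In that event consider the cores of two such minimizers. They differ in more than $\kappa n$ places, so they share at most $(2m+\delta_0-\kappa/2)n$ assigned values. By observation (ii), at most $3\delta_0n$ other variables are constant on the set of minimizers. Energies are multiples of $y$, so $X_\ell=1$ exactly when $\ell$ is false in all minimizers. Therefore $Q_1\le m-\kappa/8$.

The term $r=1$ of \eqref{eq:der} now gives $\psi(t_0)-\psi(1)\ge b_0-o(1)$. Here $b_0>0$ does not depend on $b$, $\gamma$, $\alpha$, or $y$ once $y$ is large. With $b=b_0/2$ this is a contradiction. Hence $\psi(1)\le\Sigma_y(\alpha)+o(1)$.

Let $F$ be the formula at time $1$, less its $O(\log n)$ clauses with a repeated variable. The core of a solution in $F$ extends its core in $F_0$, by at most $2\delta_0n$ values. So two solutions of $F$ in one cluster of $F_0$ have $F$-cores within $5\delta_0n<\kappa n$, and lie in one cluster of $F$. Thus at least $N$ clusters of $F_0$ contain solutions of $F$. The level $\min(J,\lfloor\log_2N\rfloor)$ then shows, by concentration, that with high probability
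\[
x\min(\log N,\,J\log2)\le(\Sigma_y(\alpha)+o(1))n .
\]
Choose $\varepsilon<\varepsilon_0/2$ so that $\Sigma(\alpha)<xb\log2$ on $(\alpha_s-\varepsilon,\alpha_s)$, and let $y\to\infty$. This proves the lemma for a Poisson number of clauses. The comparison of cores also shows that adding clauses does not increase $N$ in this range. The case of $\lfloor\alpha n\rfloor$ clauses follows by taking a slightly smaller Poisson density.

\section{Concluding remarks}

First moment arguments for cores, such as those of \cite{AR,MS}, have to pay for rare formulas with unusually many solutions. The interpolation does not, and where it is tight it constrains every solution. The price is that our argument works only near the threshold and gives no explicit interval. The experiments of \cite{AZ} suggest that for $k=3$ all solutions have non-trivial cores from about $4.254$ on.

It is natural to expect that $\frac1n\log N$ converges exactly to the Survey Propagation complexity on a whole interval below $\alpha_s$. One would also like to count the components under single flips. Theorem~\ref{thm:main} bounds their number from below. A matching upper bound would require control of the $\delta n$ exceptional variables in each cluster.

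\end{document}
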